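\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pd}{\partial}
\newcommand{\gm}{\gamma}
\newcommand{\lm}{\lambda}
\newcommand{\vk}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\bF}{\mathbf{F}}

\begin{document}

\title[Elastic flow with self-contact]
{Convergence to equilibrium of the elastic flow of planar curves with self-contact}
\author{Claude}
\date{Autonomous unpublished manuscript}

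\begin{abstract}
We study the $L^2$-gradient flow of the length-penalized bending energy for planar curves which may touch, but not cross, themselves. For closed curves, and for open curves with clamped or Navier ends, we prove that every initial curve of finite energy has a unique global evolution, and that this evolution converges to an equilibrium made of finitely many elastic arcs. For closed curves we prove a global gradient inequality whose constant is polynomial in the energy. It gives a fourth order analogue of the Gage--Hamilton--Grayson theorem: the flow of any Jordan curve is smooth and embedded after a time polynomial in the initial energy, and converges exponentially to a round circle.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The elastic flow, or shortening-straightening flow, moves a planar curve with curvature $\vk$ by the normal velocity
\begin{equation}\label{flow}
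V=-2\vk_{ss}-\vk^3+\lm^2\vk,\qquad \lm>0.
\end{equation}
Its long time behaviour is well understood for immersed curves. Solutions are global and subconverge to elasticae \cite{DKS,Lin,Polden}. Novaga and Okabe \cite{NO} showed that the whole trajectory converges if each energy level carries finitely many equilibria. Convergence was later derived from the \L ojasiewicz--Simon inequality \cite{DPS,MP}; see the survey \cite{MPP}.

These theorems allow the curve to pass through itself, and it does so: \eqref{flow} does not preserve embeddedness \cite{Blatt}. M\"uller and Rupp \cite{MR} proved that closed curves of small energy stay embedded and converge to a circle, and Miura, M\"uller and Rupp \cite{MMR} found the optimal energy threshold. Above it, an impenetrable wire is no longer described by \eqref{flow}, because contact forces appear. Static problems with self-contact have a long history \cite{FKR,vdM,DMN,RvdM}, and self-avoiding flows have been computed by penalization \cite{DMR,BRR}. Weak solutions of elastic flows have been constructed for graphs above a fixed obstacle \cite{Mueller,OY}. To our knowledge, existence, uniqueness and convergence have not been established when the obstacle is the moving curve itself.

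In this paper we prove all three, for arbitrary initial energy. The equation is
\begin{equation}\label{cflow}
V=-2\vk_{ss}-\vk^3+\lm^2\vk+\mu ,
\end{equation}
where the measure $\mu$ is the frictionless force which prevents crossing. Any number of strands may be in contact, along an arbitrary closed set. We treat closed curves, and open curves with the boundary conditions of \cite{NO}:
\begin{enumerate}
\item[(i)] $\gm(0)=(0,0)$, \ $\gm(1)=(R,0)$, \ $\gm_s(0)=\tau_0$, \ $\gm_s(1)=\tau_1$ \ (clamped);
\item[(ii)] $\gm(0)=(0,0)$, \ $\gm(1)=(R,0)$, \ $\vk(0)=\vk(1)=\alpha$ \ (Navier).
\end{enumerate}
Here $R>0$, $|\tau_0|=|\tau_1|=1$ and $|\alpha|<\lm$. Our results are the following.
\begin{itemize}
\item Every non-crossing initial curve of class $H^2$ has a unique global evolution. It agrees with \eqref{flow} while it is embedded (Theorem \ref{wellposed}).
\item Every solution converges to a single equilibrium, which consists of finitely many elastic arcs. No assumption on the set of equilibria is needed (Theorem \ref{convergence}).
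\item For closed curves and $\lm=1$, the energy $\mE=\int(\vk^2+1)\,ds$ satisfies
\[
\mE-4\pi\le C\,\mE^{70}\int V^2\,ds
\]
with an absolute constant $C$ (Theorem \ref{global}). Thus a wire cannot jam, and cannot even be delayed for more than a polynomial time, however it is coiled. Every closed solution converges to a round circle (Theorem \ref{grayson}), as rescaled embedded solutions of the curve shortening flow do \cite{GH,Grayson}.
\end{itemize}

The paper is organized as follows. Simon's method \cite{Simon} does not apply directly, since the admissible curves form a set with infinitely many corners. In Section \ref{hilbert} we give a substitute on convex subsets of a Hilbert space. It reduces the gradient inequality to the subanalyticity of a function of finitely many variables. In Section \ref{geometric} we find coordinates in which the non-crossing constraint is convex, define the flow, and prove convergence. The key step is a bound on the number of contacts, obtained by a cut-and-paste argument; compare \cite{DMN,MY} for such arguments in static problems. Section \ref{closed} concerns closed curves. There we use an idea from the proof of the carpenter's rule theorem by Connelly, Demaine and Rote \cite{CDR} (see also \cite{Pardon}), namely to examine the extrema of the Maxwell--Cremona lifting of a stress. In our setting the lifting jumps across the curve by twice the curvature, and the argument has to be quantitative.

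Appendix A proves the required subanalyticity, and Appendix B proves existence and uniqueness.

\section{Gradient inequalities in Hilbert spaces}\label{hilbert}

Let $\mC$ be a nonempty, closed, bounded and convex subset of a Hilbert space $\mH$. Let $F$ be of class $C^2$ near $\mC$ and bounded on $\mC$. We assume that there are a bounded linear map $\Pi:\mH\to\R^n$ and $c>0$ such that
\begin{equation}\label{strong}
D^2F(u)[w,w]+|\Pi w|^2\ge c\|w\|^2\qquad\text{for } u\in\mC,\ w\in\mH .
\end{equation}
For $u\in\mC$ let $\pd F(u)$ be the set of $\zeta\in\mH^*$ such that $DF(u)[v-u]\ge\zeta(v-u)$ for all $v\in\mC$. For $q\in\R^n$ the functional
\[
G_q(v)=F(v)+\tfrac12|\Pi v-q|^2
\]
is strongly convex on $\mC$, so it has a unique minimizer $v_q\in\mC$. Put $\vp(q)=G_q(v_q)$. This is a finite dimensional variant of the Moreau envelope.

\begin{lem}\label{envelope}
The map $q\mapsto v_q$ is Lipschitz, and $\vp$ is of class $C^1$. If $\zeta\in\pd F(u)$ and $q=\Pi u$, then
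\[
\|v_q-u\|+|\nabla\vp(q)|\le C\|\zeta\|,\qquad 0\le F(u)-\vp(q)\le C\|\zeta\|^2 .
\]
\end{lem}

\begin{proof}
Adding the variational inequalities of $v_q$ and $v_{q'}$ gives
$c\|v_q-v_{q'}\|^2\le (q-q')\cdot\Pi(v_q-v_{q'})$, so $v_q$ is Lipschitz. We also have
\[
\vp(q')\le G_{q'}(v_q)=\vp(q)+(q-\Pi v_q)\cdot(q'-q)+\tfrac12|q'-q|^2 .
\]
Together with the same inequality for $q$ and $q'$ exchanged, this shows that $\nabla\vp(q)=q-\Pi v_q$. If $q=\Pi u$, then $G_q(u)=F(u)$ and $DG_q(u)=DF(u)$. Hence
\[
F(u)\ge\vp(q)\ge F(u)+\zeta(v_q-u)+\tfrac c2\|v_q-u\|^2,
\]
and the estimates follow.
\end{proof}

\begin{thm}\label{abstract}
Suppose that $0\in\pd F(u_0)$ and that $\vp$ is subanalytic near $q_0=\Pi u_0$. Then there are $\theta\in(0,\frac12]$ and $C>0$ such that
\[
|F(u)-F(u_0)|^{1-\theta}\le C\|\zeta\|
\]
whenever $u\in\mC$, $\zeta\in\pd F(u)$, and $\Pi u$ is close enough to $q_0$.
\end{thm}

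\begin{proof}
A subanalytic $C^1$ function satisfies $|\vp(q)-\vp(q_0)|^{1-\theta}\le C|\nabla\vp(q)|$ near $q_0$, for some $\theta\in(0,\frac12]$; see \cite{Kurdyka} or \cite[Theorem 3.1]{BDL}. Lemma \ref{envelope} gives $\vp(q_0)=F(u_0)$, and then
$|F(u)-F(u_0)|\le C\|\zeta\|^{1/(1-\theta)}+C\|\zeta\|^2$.
This proves the claim if $\|\zeta\|\le1$. If $\|\zeta\|>1$, it holds because $F$ is bounded.
\end{proof}

\section{Geometric gradient flows with self-contact}\label{geometric}

Let $I=\R/\Z$ or $I=[0,1]$. The unit tangent of a curve is $\tau$, its rotation by $+\pi/2$ is $\nu$, and $\tau_s=\vk\nu$. The energy is
\[
\mE(\gm)=\int_\gm(\vk^2-2\alpha\vk+\lm^2)\,ds,
\]
where $\alpha=0$ except in case (ii). Since $|\alpha|<\lm$, a bound on $\mE$ bounds $\int\vk^2ds$ and the length $L$ from above. It also bounds $L$ from below, because $L\ge R$ for open curves and $L\int\vk^2ds\ge4\pi^2$ for closed ones. An \emph{elastic arc} is an arc on which $2\vk_{ss}+\vk^3-\lm^2\vk=0$. Reparametrizations preserve the orientation.

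\subsection{Non-crossing curves}

Let $\mX$ be the set of $C^1$ immersions $I\to\R^2$ with the prescribed endpoints, if any, and in case (i) with the prescribed end tangents. A non-crossing curve is a limit of embedded ones. We want the limit to remember how coinciding strands are stacked. For embedded $\gm,\sigma\in\mX$ we therefore define $d(\gm,\sigma)$ as the minimum of $1$ and the infimum of the $C^1$-diameters of all paths of embedded curves in $\mX$ from $\gm$ to $\sigma$. This is a metric. Its Cauchy sequences converge in $C^1$, so each point of the completion has an underlying curve.

\begin{dfn}
A \emph{configuration} is a point of this completion whose underlying curve is an immersion of class $H^2$. The metric space of configurations is denoted by $\mK$.
\end{dfn}

We use the same letter for a configuration and its curve. The next lemma shows that $\mK$ is locally convex in suitable coordinates.

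\begin{lem}\label{chart}
Let $\gm_0\in\mX$ be a $C^1$-limit of embedded curves of $\mX$. There are an analytic map $X$ from a neighbourhood of $I\times[-\delta,\delta]$ to $\R^2$ with $\det DX>0$, a number $r>0$, and $u_0\in C^1(I)$ with $|u_0|<\delta-r$, with the following properties. Write
\[
\gm^u(x)=X(x,u(x)),\qquad B=\{u:\ \|u-u_0\|_{C^1}<r,\ \gm^u\in\mX\}.
\]
\begin{enumerate}
\item[(a)] $B$ is convex, and $\gm_0=\gm^{u_0}\circ h_0$ for a diffeomorphism $h_0$. For some convex $C^1$-neighbourhood $U$ of $h_0$ among diffeomorphisms, $(u,h)\mapsto\gm^u\circ h$ maps $B\times U$ homeomorphically onto an open set $\mN\subset\mX$.
\item[(b)] There are finitely many analytic embeddings $\Psi:[-a,a]\times[-b,b]\to\R^2$, called boxes, whose interiors cover $\gm^u(I)$ for all $u\in B$. In the coordinates $(z,y)$ of a box, the part of $\gm^u$ in that box consists of finitely many graphs, called sheets,
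\begin{equation}\label{sheets}
y=f_i[u](z)=\pm u(h_i(z))+g_i(z),\qquad z\in J_i .
\end{equation}
The signs, the analytic functions $h_i,g_i$ and the intervals $J_i$ do not depend on $u$. Moreover $h_i'\ne0$, $|f_i[u]|<b/2$, and $J_i=[-a,a]$, except that $J_i$ is $[0,a]$ or $[-a,0]$ for a sheet containing an endpoint of the curve.
\item[(c)] The configurations with curve in $\mN$ form a disjoint union of finitely many open subsets of $\mK$. After a suitable numbering of the sheets, each of these subsets is identified by {\rm(a)} with $K\times(U\cap H^2)$ in the $C^1$-topology, where
\[
K=\{u\in B\cap H^2:\ f_i[u]\le f_j[u]\text{ on }J_i\cap J_j\text{ for }i<j,\text{ in every box}\}.
\]
The set $K$ is convex and contains a smooth $u_*$ for which all the inequalities are strict.
\end{enumerate}
\end{lem}

\begin{proof}
Transversal crossings persist under perturbation. Hence all strands of $\gm_0$ which pass through a given point have the same tangent line. This line depends continuously on the point of $\gm_0(I)$, except possibly at the two endpoints, where the terminal strand may add a second line. Near an endpoint choose a constant line transversal to both. Interpolate it with the normal line by a cutoff function; this is possible because the lines transversal to a given line form an affine space. We get a continuous line field on $\gm_0(I)$, transversal to every strand. By extension and polynomial approximation there is an analytic line field near $\gm_0(I)$ with the same property. We call its integral curves leaves.

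(a) Let $Y(x,y)$ be the point at signed arclength $y$ on the leaf through $\gm_0(x)$, where $y>0$ on the side of $\nu(x)$. If $\gm_0$ is open we first extend it slightly. For small $y$ the map $Y$ is a $C^1$ immersion. So each curve which is $C^1$-close to $\gm_0$ and has the same endpoints can be written uniquely as $Y(h,v)$, with $(h,v)$ close to $(\mathrm{id},0)$ in $C^1$. Choose such a curve $\bar\gm=Y(h,v)$ which is analytic, and define $X$ from $\bar\gm$ as $Y$ was defined from $\gm_0$. Then $X$ is analytic and $X(x,y)=Y(h(x),y+v(x))$. Thus $\gm_0\circ h=\gm^{u_0}$ with $u_0=-v$. Lifting nearby curves through $X$ gives the homeomorphism. The boundary conditions prescribe $u$, and in case (i) also $u'$, on $\pd I$. Hence $B$ is convex.

(b) Let $p\in\gm_0(I)$ have the preimages $x_1,\dots,x_n$ under $\gm^{u_0}$. Take a short segment through $p$ transversal to the leaves, with coordinate $z$ vanishing at $p$. Let $\Psi(z,y)$ be the point at arclength $y$ on the leaf through $z$. Near $(x_i,u_0(x_i))$ the map $\Psi^{-1}\circ X$ sends vertical lines isometrically to vertical lines, which gives \eqref{sheets}. Choose $b$ so small that only parameters near the $x_i$ are mapped into the box, and then choose $a\ll b$. Finitely many of these boxes cover $\gm_0(I)$, and (b) holds after decreasing $r$.

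(c) The curve $\gm^u$ is embedded if and only if the sheets in every box are disjoint. In that case they are linearly ordered, since every $J_i$ contains $0$. The functions $u\in B$ which realize given strict orders form a convex, relatively open set. So the embedded curves in $\mN$ fall into finitely many components, each convex in the coordinates $(u,h)$. Each component contains some $\gm^{u_*}\circ h$ with $u_*$ smooth. Its closure is described by the weak inequalities, because these become strict when $u$ is replaced by
\begin{equation}\label{open}
(1-\eta)u+\eta u_*,\qquad 0<\eta\le1 .
\end{equation}
A $d$-Cauchy sequence with limit in $\mN$ eventually stays in one component, and so does every sequence $d$-close to it. Conversely, two sequences in one component with the same $C^1$-limit in $\mN$ are joined by segments in $(u,h)$, whose $C^1$-diameters tend to zero. This proves (c).
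\end{proof}

We call $K$ a \emph{chart}.

\begin{lem}\label{basic}
{\rm(1)} A sequence in $\mK$ with bounded energy has a subsequence which converges in $\mK$, after reparametrization and, for closed curves, translation.

{\rm(2)} Let $v\in K$ and $\tilde v\in B\cap H^2$. Suppose that $\gm^{\tilde v}$ differs from $\gm^v$ only inside one box, and that the inequalities defining $K$ hold for $\tilde v$ in that box. Then $\tilde v\in K$.
\end{lem}

\begin{proof}
(1) The constant speed parametrizations subconverge, weakly in $H^2$ and strongly in $C^1$, to an immersion. Apply Lemma \ref{chart} to the limit. A further subsequence lies in one of the finitely many sets in (c).

(2) For $0\le\beta\le1$ and $0<\eta\le1$, the function $(1-\eta)(v+\beta(\tilde v-v))+\eta u_*$ gives disjoint sheets in that box. Outside the box it gives the same curve as for $\beta=0$. All these curves are therefore embedded, and lie in the same component. Take $\beta=1$ and let $\eta\to0$.
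\end{proof}

In a chart the energy has the form
\[
\mE(u):=\mE(\gm^u)=\int_I\big(a_2\,(u'')^2+a_1u''+a_0\big)\,dx,
\]
where the $a_j=a_j(x,u,u')$ are analytic and $a_2>0$. Thus $\mE$ is smooth, coercive and weakly lower semicontinuous on $B\cap H^2$. On $H^2$-bounded sets, $D^2\mE(u)[w,w]$ differs from $2\int a_2(w'')^2$ by at most $C\|w\|_{C^1}\|w\|_{H^2}$. By interpolation we obtain on such sets
\begin{align}
D^2\mE(u)[w,w]&\ge 2c\|w\|_{H^2}^2-2C\|w\|_{L^2}^2,\label{garding}\\
\mE(v)&\ge\mE(u)+D\mE(u)[v-u]+c\|v-u\|_{H^2}^2-C\|v-u\|_{L^2}^2.\label{semiconvex}
\end{align}
In particular, weak convergence in $H^2$ and convergence of the energy together imply strong convergence.

\subsection{The flow}

\begin{dfn}\label{solution}
For $\gm\in\mK$ let $\pd\mE(\gm)$ be the set of $W\in L^2(ds)$ such that
\[
\mE(\sigma)\ge\mE(\gm)+\int_\gm W\,\nu\cdot(\sigma-\gm)\,ds-o(\|\sigma-\gm\|_{H^2})
\]
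as $\sigma\to\gm$ both in $\mK$ and in $H^2$. We call $\gm$ an \emph{equilibrium} if $0\in\pd\mE(\gm)$. A \emph{solution} is a continuous map $\gm:[0,\infty)\to\mK$ which belongs to $L^\infty(0,T;H^2)\cap H^1(0,T;L^2)$ for all $T$, and whose normal velocity $V=\pd_t\gm\cdot\nu$ satisfies $-V(t)\in\pd\mE(\gm(t))$ for almost every $t$.
\end{dfn}

We write $\|W\|$ for the norm in $L^2(ds)$. To express the definition in a chart, put $\omega=X_y\cdot\nu>0$. Let $\sigma=\gm^v\circ k$ tend to $\gm=\gm^u\circ h$ in $C^1$. Splitting $\sigma-\gm$ into $\gm^v\circ k-\gm^v\circ h$ and $(\gm^v-\gm^u)\circ h$, we find, uniformly on $I$,
\begin{equation}\label{compare}
|v-u|\circ h\le C|\sigma-\gm|,\qquad
\nu\cdot(\sigma-\gm)=\big(\omega\,(v-u)\big)\circ h+o(1)|\sigma-\gm| .
\end{equation}
It follows that $W\in\pd\mE(\gm^u)$ if and only if
\begin{equation}\label{VIstatic}
D\mE(u)[v-u]\ge\int W\omega\,(v-u)\,ds\qquad\text{for all }v\in K .
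\end{equation}
Indeed, necessity follows by moving along the segment from $u$ to $v$, and sufficiency follows from \eqref{semiconvex} and \eqref{compare}. By \eqref{compare} again, a solution lying in a chart is a reparametrization of $\gm^{u(t)}$, where $u\in L^\infty(H^2)\cap H^1(L^2)$ and $V=\omega u_t$. The flow thus becomes the variational inequality
\begin{equation}\label{VI}
u(t)\in K,\qquad \int_I m\,u_t\,(v-u)\,dx+D\mE(u)[v-u]\ge0\quad\text{for all }v\in K,
\end{equation}
with the smooth positive weight $m(x,u,u')=\omega^2|\pd_x\gm^u|$.

Next we identify the contact force. Let $S$ be the disjoint union of the intervals $J_i\cap J_j$, over all boxes and all $i<j$. For closed curves we use only $j=i+1$, which is enough to define $K$. The gaps $f_j[u]-f_i[u]$ form a function $\Delta[u]\in C(S)$. It is affine in $u$, and we denote its linear part by $\Delta'$.

\begin{lem}\label{force}
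Let $W\in\pd\mE(\gm^u)$ and $Z=\{\Delta[u]=0\}\subset S$. Then $u\in W^{3,\infty}$, and there is a finite measure $\varpi\ge0$ on $Z$ such that, in the interior of $I$,
\begin{equation}\label{EL}
2\vk_{ss}+\vk^3-\lm^2\vk=W+\mu,\qquad \int\psi\,d\mu=\int_Z\Delta'(\psi/\omega)\,d\varpi .
\end{equation}
In case {\rm(ii)} we have $\vk=\alpha$ on $\pd I$.
\end{lem}

\begin{proof}
For $w\in H^2$ satisfying the homogeneous boundary conditions of $B$, let $\Lambda(w)=D\mE(u)[w]-\int W\omega w\,ds$. If $\Delta'w>0$ on $Z$, then $u+\beta w\in K$ for small $\beta>0$, so $\Lambda(w)\ge0$. Since $\Delta'(u_*-u)>0$ on $Z$, the same conclusion holds if $\Delta'w\ge0$ on $Z$. Hence $\Lambda$ defines a positive functional on a subspace of $C(Z)$ which contains a strictly positive function. By the Hahn--Banach and Riesz theorems, $\Lambda(w)=\int_Z\Delta'w\,d\varpi$ with $\varpi\ge0$.

This identity shows that $|(2a_2u''+a_1)'|\le C(1+|u''|^2)\in L^1$. So $u''$ is bounded, and then Lipschitz. In particular $\omega\in W^{2,\infty}$, and with $\psi=\omega w$ the first variation takes its usual form
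\[
D\mE(u)[w]=\int\big(2(\vk-\alpha)\psi_{ss}+(\vk^3-\lm^2\vk)\psi\big)\,ds .
\]
This gives \eqref{EL}. In case (ii) the boundary values of $\psi_s$ are free, so $\vk=\alpha$ on $\pd I$.
\end{proof}

Thus solutions satisfy \eqref{cflow} and the boundary conditions for almost every $t$. The force $\mu$ acts only where strands touch, and pushes them apart. The following theorem is proved in Appendix B.

\begin{thm}\label{wellposed}
For every $\gm_0\in\mK$ there is a solution with $\gm(0)=\gm_0$. It is unique up to reparametrization, and
\begin{equation}\label{energy}
\mE(\gm(t))+\int_0^t\|V\|^2\,dt'=\mE(\gm_0)\qquad\text{for all }t\ge0 .
\end{equation}
It agrees with a smooth solution of \eqref{flow} with the same data as long as the latter is embedded. Conversely, on an open time interval where it is embedded, it is, after reparametrization, a smooth solution of \eqref{flow} in the interior of $I$.
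\end{thm}

\subsection{Convergence}

Let $\gm^{u_0}$ be an equilibrium, and let $K$ be a chart centred at it. We set up Section \ref{hilbert} with $\mH=H^2(I)$ and $F=\mE$. Choose a polynomial $\bar u$, trigonometric if $I=\R/\Z$, with $\|\bar u-u_0\|_{C^1}\le r/8$. Put
\[
K'=\{v\in K:\|v-\bar u\|_{C^1}\le r/2\},\qquad \mC=\{v\in K':\|v\|_{H^2}\le C_0\},
\]
where $C_0$ is so large that $\mC$ contains every $v\in K'$ with $\mE(v)\le\mE(u_0)+1$. Take equally spaced \emph{nodes} $x_1,\dots,x_n\in I$, and let $\Pi w=(w(x_1),\dots,w(x_n))$. Since
\[
\|w\|_{L^2}^2\le Cn^{-1}|\Pi w|^2+Cn^{-2}\|w'\|_{L^2}^2,
\]
inequality \eqref{garding} implies \eqref{strong} for large $n$. By Lemma \ref{envelope} we have $v_{q_0}=u_0$. For $q$ near $q_0$ it follows that $\|v_q-\bar u\|_{C^1}\le r/4$, and that $v_q$ is the unique minimizer of $G_q$ in all of $K'$.

\begin{lem}\label{finite}
Fix $n$ sufficiently large. There is $n_0$ such that, for all $q$ near $q_0$, the curve $\gm^{v_q}$ consists of at most $n_0$ elastic arcs. Its multiple points form a finite union of points and arcs.
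\end{lem}

\begin{proof}
Fix a box and write $f_i=f_i[v_q]$. Remove from $(-a,a)$ the point $0$ and all points $z$ for which some $h_i(z)$ is a node. Let $J$ be one of the remaining intervals. Let $f_i\le f_j$ be consecutive among the sheets defined over $J$; then $|J|\le C/n$. We claim that $\{z\in J:f_i(z)=f_j(z)\}$ is connected.

Suppose that $g=f_j-f_i$ vanishes at two points $z_1<z_2$ of $J$. Since $g\ge0$, so does $g'$. Hence $g\mathbf 1_{[z_1,z_2]}$ belongs to $H^2$, and its $C^1$-norm is at most $Cn^{-1/2}$, with $C$ independent of $n$ and $q$. Of the two arcs over $[z_1,z_2]$, take one with the smaller value of $\int(\vk^2+\lm^2)ds$, and put a copy of it in place of the other. This preserves the order in the box. If $n$ is large, Lemma \ref{basic} shows that the new function belongs to $K'$. The values at the nodes do not change. Neither does $\int\vk\,ds$, which is invariant under regular homotopies fixed near $\pd I$. So $G_q$ does not increase. Since the minimizer is unique, $g=0$ on $[z_1,z_2]$, which proves the claim.

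Therefore $J$ splits into a bounded number of intervals, in the interior of which any two consecutive sheets either coincide or are disjoint. There a maximal group of coinciding sheets can be moved together by any small, smooth, compactly supported function. By Lemma \ref{basic} we stay in $K'$, and $\Pi$ does not change. The common graph is thus a critical point of $\int(\vk^2+\lm^2)ds$, that is, an elastic arc.
\end{proof}

In Appendix A we deduce from Lemma \ref{finite} that $\vp$ is subanalytic near $q_0$. If $W\in\pd\mE(\gm^u)$ and $u\in\mC$, then by \eqref{VIstatic} the functional $\zeta(w)=\int W\omega w\,ds$ belongs to $\pd F(u)$, and $\|\zeta\|\le C\|W\|$. On $H^2$-bounded sets, closeness in $L^2$ implies closeness in $C^1$. Theorem \ref{abstract} now gives the following inequality.

\begin{prop}\label{LS}
There are $\theta\in(0,\frac12]$ and $r_1,C>0$ with this property. If $u\in K$, $\|u-u_0\|_{L^2}\le r_1$ and $\mE(u)\le\mE(u_0)+1$, then $\|u-u_0\|_{C^1}\le r/4$ and
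\[
|\mE(u)-\mE(u_0)|^{1-\theta}\le C\|W\|\qquad\text{for all }W\in\pd\mE(\gm^u).
\]
\end{prop}

We come to the main result of this section.

\begin{thm}\label{convergence}
Let $\gm$ be a solution, either closed or satisfying {\rm(i)} or {\rm(ii)}. Then $\int_0^\infty\|V\|\,dt<\infty$. After reparametrization, $\gm(t)$ converges in $\mK$ and in $H^2$ to an equilibrium as $t\to\infty$.

Every equilibrium is a $C^{2,1}$ curve made of finitely many elastic arcs, and its multiple points form a finite union of points and arcs. Only finitely many energies of equilibria lie below any given level.
\end{thm}

\begin{proof}
We begin with a closure property. Let $u_j\in K$ be bounded in $H^2$ and converge to $u\in K$ in $C^1$. Suppose that $W_j\in\pd\mE(\gm^{u_j})$ and $\|W_j\|\to0$. By \eqref{semiconvex} and \eqref{VIstatic},
\[
\mE(u_j)+c\|u_j-u\|^2_{H^2}\le\mE(u)+o(1).
\]
Lower semicontinuity gives $u_j\to u$ in $H^2$. Hence $\mE(u_j)\to\mE(u)$, and by \eqref{VIstatic} the curve $\gm^u$ is an equilibrium.

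Let $E_\infty=\lim_{t\to\infty}\mE(\gm(t))$. By \eqref{energy} there are $t_j\to\infty$ with $-V(t_j)\in\pd\mE(\gm(t_j))$ and $\|V(t_j)\|\to0$. By Lemma \ref{basic} and the closure property, a subsequence of $\gm(t_j)$ converges to an equilibrium $\gm^{u_0}$ of energy $E_\infty$, after reparametrization and, for closed curves, translation.

Fix a large $j$ and the corresponding translation, and represent the solution for $t\ge t_j$ by $u(t)$ in the chart centred at $u_0$. As long as $\|u(t)-u_0\|_{L^2}\le r_1$ and $\mE(u(t))>E_\infty$, Proposition \ref{LS} gives
\[
-\frac{d}{dt}\big(\mE(u(t))-E_\infty\big)^\theta\ge c\|V\|\ge c'\|u_t\|_{L^2}.
\]
If the energy reaches $E_\infty$, the solution is stationary from then on. So the $L^2$-length of the trajectory is at most $C(\mE(\gm(t_j))-E_\infty)^\theta$ for as long as it stays in the ball of radius $r_1$. For $j$ large it can therefore never leave this ball. It follows that $\int_0^\infty\|V\|dt<\infty$, and that $u(t)$ converges in $L^2$, hence in $C^1$. By the closure property the limit is an equilibrium of energy $E_\infty$. The convergence is then strong in $H^2$.

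The description of equilibria follows from Lemma \ref{force} and from Lemma \ref{finite} with $q=q_0$. Finally, a sequence of equilibria with bounded, pairwise distinct energies would subconverge in $H^2$ to an equilibrium. This would contradict Proposition \ref{LS} with $W=0$.
\end{proof}

\begin{rem}
For open curves the contact force can persist in the limit. In case (i) the flow preserves $\int\vk\,ds$, and embedded spirals make this integral arbitrarily large. By Euler's classification, an elastic arc with $|\int\vk\,ds|>4\pi$ either crosses itself transversally or lies on a circle of radius $1/\lm$. So if $R>2/\lm$ and $|\int_{\gm_0}\vk\,ds|>4\pi$, the limit has $\mu\ne0$.
\end{rem}

\section{Application to closed curves}\label{closed}

In this section $I=\R/\Z$. Replacing $\gm(t)$ by $\lm\gm(\lm^{-4}t)$, we assume that $\lm=1$. We orient Jordan curves counterclockwise, so that $\nu$ points inwards. Then $\int\vk\,ds=2\pi$, and
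\[
\mE(\gm)-4\pi=\int_\gm(\vk-1)^2ds .
\]
The letters $C$ and $c$ now denote positive absolute constants.

\begin{thm}\label{global}
Every closed configuration $\gm$ and every $W\in\pd\mE(\gm)$ satisfy
\[
\mE(\gm)-4\pi\le C\,\mE(\gm)^{70}\,\|W\|^2 .
\]
\end{thm}

We have not tried to optimize the exponent. Large circles show that it cannot be smaller than $2$.

Write $E=\mE(\gm)\ge4\pi$. Then $L$, $\int\vk^2ds$ and $\int|\vk|\,ds$ are at most $E$. Let $c_0$ be a small absolute constant, to be chosen below. The theorem is trivial if $\|W\|\ge c_0E^{-69/2}$. So we may fix $\ve$ such that
\begin{equation}\label{small}
E^{3/2}\|W\|<\ve<c_0E^{-33}.
\end{equation}

\subsection{The contact forces}

Write $\gm=\gm^u$ in a chart, and let $\gm_\eta$ be the Jordan curve given by \eqref{open}. By Lemma \ref{force}, $\gm_\eta\to\gm$ in $C^2$ as $\eta\to0$. Let $\Omega_1$ be the inside and $\Omega_2$ the outside of $\gm_\eta$.

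A point of the set $Z$ in Lemma \ref{force} determines a pair of parameters $x=h_i(z)$, $x'=h_{i+1}(z)$ with $\gm(x)=\gm(x')$. The points $\gm_\eta(x)$ and $\gm_\eta(x')$ are joined by a leaf segment of length $O(\eta)$ whose interior lies in $\Omega_1$ or in $\Omega_2$. We call the pair \emph{inner} or \emph{outer} accordingly, and write $Z=Z_1\cup Z_2$. A parameter belongs to at most one pair of each type. The vector $X_y$ points into $\Omega_1$, so the signs in \eqref{sheets} are $(+,-)$ for an inner pair and $(-,+)$ for an outer pair. Consequently $\tau(x')=-\tau(x)$ and $\omega(x')=\omega(x)$. After dividing $\varpi$ by $\omega$, we have
\begin{equation}\label{mu}
\mu=\int_{Z_2}(\delta_x+\delta_{x'})\,d\varpi-\int_{Z_1}(\delta_x+\delta_{x'})\,d\varpi .
\end{equation}
Put $\bF=(\vk^2-1)\tau+2\vk_s\nu$. Equation \eqref{EL} says that $\bF_s=(W+\mu)\nu$. Hence, for $\phi\in H^2(I;\R^2)$,
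\begin{equation}\label{weak}
\int\phi\cdot\nu\,d\mu=\int\big(2\vk\,\nu\cdot\phi_{ss}+(1-3\vk^2)\,\tau\cdot\phi_s-W\nu\cdot\phi\big)\,ds .
\end{equation}
Fix $\ell=c/E$ so small that the tangents of $\gm$ and of $\gm_\eta$, for small $\eta$, turn by less than $1/100$ on every arc of length $400\ell$.

\begin{lem}\label{bounds}
We have $\varpi(Z)+\|\bF\|_\infty+\|\vk\|_\infty^2\le CE^5$.
\end{lem}

\begin{proof}
We test \eqref{weak} with a field which spreads the strands apart. Cover the plane by discs $B(z_j,\ell)$ whose doubles have bounded overlap. Choose $\chi_j\in C_c^\infty(B(z_j,2\ell))$ with $0\le\chi_j\le1$, $\chi_j=1$ on $B(z_j,\ell)$, and $|D^k\chi_j|\le C\ell^{-k}$ for $k=1,2$.

Fix a small $\eta$, and consider those components of $\gm_\eta\cap B(z_j,100\ell)$ which meet $B(z_j,3\ell)$. They are almost straight, and there are at most $CL/\ell\le CE^2$ of them. The angle between any two is less than $1/2$, since otherwise they would cross. So there is a unit vector $e_j$ with $|e_j\cdot\nu|\ge1/2$ on all of them, and each meets the line $z_j+\R e_j$ once. Number them in the direction of $e_j$, and let $i_j(x)$ be the number of the component containing $\gm_\eta(x)$. This function is defined and locally constant near the support of $\chi_j\circ\gm$. Put
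\[
\phi=\sum_j i_j\,(\chi_j\circ\gm)\,e_j .
\]
Then $|\phi|\le CE^2$, $|\phi_s|\le CE^3$ and $|\phi_{ss}|\le C(E^4+E^3|\vk|)$. The right-hand side of \eqref{weak} is thus at most $CE^5$.

Let $(x,x')$ be an inner pair with $\chi_j(\gm(x))>0$. The component of $x'$ is different from that of $x$, and lies on the side to which $\nu(x)$ points. Hence $(i_j(x')-i_j(x))\,e_j\cdot\nu(x)\ge1/2$. Summing over $j$, we get $(\phi\cdot\nu)(x)+(\phi\cdot\nu)(x')\le-1/2$. For an outer pair the same sum is at least $1/2$. By \eqref{mu}, the left-hand side of \eqref{weak} is at least $\varpi(Z)/2$.

It follows that $\bF$ differs from a constant vector $\bF_0$ by at most $CE^5$. The tangent takes every direction, so $\tau\cdot\bF_0\ge|\bF_0|/2$ on some arc of length $\ell$. The mean of $\bF\cdot\tau=\vk^2-1$ on this arc is at most $E/\ell$. Hence $|\bF_0|\le CE^5$. Finally, $\vk^2\le1+|\bF|$.
\end{proof}

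\subsection{The lifting}

Measure arclength from a point which is not an atom of either term in \eqref{mu}. With the convention $\tau\times\nu=1$, consider the affine functions
\[
A_s(z)=2\vk(s)+(z-\gm(s))\times\bF(s),\qquad z\in\R^2 .
\]
They satisfy $\pd_sA_s(z)=\big((z-\gm)\cdot\tau\big)(W+\mu)$. We integrate and put $z=\gm(s)$. For $0\le s\le L$ this gives
\begin{equation}\label{moment}
\Big|2\vk(s)-A_0(\gm(s))-\int_0^s\big(\gm(s)-\gm(s')\big)\cdot\tau(s')\,d\mu(s')\Big|\le E^{3/2}\|W\|<\ve .
\end{equation}
The kernel of this integral is continuous on $[0,L]^2$. Split $Z_1$ and $Z_2$ into finitely many pieces on which both arclength parameters vary little in $(0,L)$, and concentrate the mass of each piece at one of its points. In this way we replace $\varpi$ by finitely many distinct pairs with weights $p>0$. Their total weight is $\varpi(Z)$, and the left-hand side of \eqref{moment} is still less than $\ve$. These pairs are now fixed, and $\eta$ will be small depending on them.

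For each pair $(x,x')$ draw the straight \emph{chord} parallel to $\nu(x)$ from $\gm_\eta(x)$ to the neighbouring sheet through $\gm_\eta(x')$. Its length tends to zero with $\eta$, and it is transversal to $\gm_\eta$. Inner chords lie in $\Omega_1$ and outer chords in $\Omega_2$, apart from their endpoints. Two chords of the same type are disjoint, since they either tend to different points or lie in different gaps between sheets. The chords therefore cut $\Omega_i$ into \emph{cells} whose adjacency graph is a tree.

Define a continuous function $M_i$ on $\overline\Omega_i$, affine on each cell, by this rule: when we cross a chord of weight $p$ in the direction of its unit normal $n$, the gradient changes by $-pn$. Normalize $M_2$ to vanish on the unbounded cell. Normalize $M_1$ so that, at the point $s=0$, the affine function of $M_1$ minus that of $M_2$ equals $A_0$.

As we follow the curve past an endpoint of a chord, we cross the chord with $n=\tau(x)$ or $n=\tau(x')$. So the changes of $M_1-M_2$ reproduce the integral in \eqref{moment}, up to an error which tends to zero with $\eta$. Let $\vk_1$ be the curvature of $\gm_\eta$, and let $\vk_2=-\vk_1$. For small $\eta$ and $i=1,2$ we obtain
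\begin{equation}\label{jump}
|2\vk_i-(M_i-M_{3-i})|<\ve\quad\text{on }\gm_\eta,\qquad |\nabla M_i|\le C_1E^5,
\end{equation}
with an absolute constant $C_1\ge1$. Put
\[
\rho=C_1E^5\ve\le C_1c_0E^{-28},\qquad \Phi_i(z)=M_i(z)-\tfrac\rho2|z-z_0|^2,
\]
where $z_0$ is any point of $\gm_\eta$. The curve and all bounded cells lie in the open disc $B(z_0,E)$.

\begin{lem}\label{minimum}
If $\Phi_i$ has a local minimum relative to $\overline\Omega_i$ at $z$, then $z\in\gm_\eta$ and
\[
\vk_i(z)\,|\nabla\Phi_i(z)|\ge\rho .
\]
The gradient may be taken in any cell whose closure contains $z$.
\end{lem}

\begin{proof}
Near $z$, the function $M_i$ is the minimum of the one or two affine functions of the adjacent cells. If $A$ is one of them, then $\Phi=A-\frac\rho2|\cdot-z_0|^2$ also has a local minimum relative to $\overline\Omega_i$ at $z$. Since $\Phi$ is strictly concave, $z$ is a boundary point. The vector $\nabla\Phi(z)$ is a nonnegative multiple of the inner normal of $\Omega_i$. Hence $0\le(\Phi\circ\gm_\eta)_{ss}=\vk_i|\nabla\Phi|-\rho$ at $z$.
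\end{proof}

\begin{lem}\label{lower}
We have $M_i\ge-\rho E^2/2$ for $i=1,2$.
\end{lem}

\begin{proof}
Minimize $\Phi_i(z)$ over $i\in\{1,2\}$ and $z\in\overline\Omega_i$ with $|z-z_0|\le E$. Suppose that the minimum is attained at a point with $|z-z_0|<E$. By Lemma \ref{minimum} we have $z\in\gm_\eta$. Then $M_i(z)\le M_{3-i}(z)$, so $2\vk_i(z)<\ve$ by \eqref{jump}. Lemma \ref{minimum} now gives
\[
\rho<\tfrac\ve2(C_1E^5+\rho E)\le\rho,
\]
which is absurd. So the minimum is attained on the circle $|z-z_0|=E$, where $M_2=0$. It equals $-\rho E^2/2$.
\end{proof}

This lower bound limits the force at each contact in terms of the forces at the preceding ones. By itself it would allow the forces to grow exponentially along a chain of contacts. To exclude this we follow a chain along which $\Phi_2$ decreases.

\begin{lem}\label{nochord}
If $c_0$ is small enough, there are no outer chords.
\end{lem}

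\begin{proof}
Suppose otherwise. Let $\Gamma_0$ be a chord on the boundary of the unbounded cell, let $Q_1$ be the cell behind it, and take $z_0$ to be an endpoint of $\Gamma_0$. Write $p_0$ for the weight of $\Gamma_0$ and $n_0$ for its normal into $Q_1$. Then $M_2=-p_0(z-z_0)\cdot n_0$ on $Q_1$. The boundary of $Q_1$ contains an arc of $\gm_\eta$, of length independent of $\eta$, which leaves $z_0$ almost in the direction $n_0$. Hence, for small $\eta$,
\[
\min_{\overline Q_1}\Phi_2<\min_{\Gamma_0}\Phi_2\le0 .
\]

Suppose that we have entered a cell $Q_j$ through a chord $\Gamma_{j-1}$, and that the minimum of $\Phi_2$ on $\overline Q_j$ is smaller than its minimum on $\Gamma_{j-1}$. Let $z_j$ be a minimum point on $\overline Q_j$. If $z_j$ is a local minimum relative to $\overline\Omega_2$, we stop. If not, $z_j$ lies on a chord $\Gamma_j\ne\Gamma_{j-1}$, and $\Phi_2$ takes still smaller values in the cell $Q_{j+1}$ behind it. We move away from the root of a finite tree, so we stop at some $z_k$. For $0\le j\le k$ we have $\Phi_2(z_j)\le0$, and therefore
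\begin{equation}\label{low}
M_2(z_j)\le\rho E^2/2 .
\end{equation}

We show that $\nabla M_2$ stays small along this chain. The periodic function $w=M_2\circ\gm_\eta+\rho E^2/2$ is nonnegative by Lemma \ref{lower}. Its corners are concave, so by \eqref{jump} and Lemma \ref{bounds} it satisfies $w_{ss}\le CE^8$ in the sense of distributions. Its one-sided derivatives therefore obey $|w_s|^2\le CE^8w$.

Let $\xi_j$ be the gradient of $M_2$ on $Q_j$, with $\xi_0=0$. Then $\xi_{j+1}=\xi_j-p_jn_j$, where $p_j$ is the weight of $\Gamma_j$ and $n_j$ is its normal into $Q_{j+1}$. At an endpoint of $\Gamma_j$ we have $w\le\rho E^2+o(1)$ as $\eta\to0$, by \eqref{low}. One of the one-sided derivatives there is $\pm\xi_{j+1}\cdot n_j+o(1)$. So $|\xi_{j+1}\cdot n_j|\le CE^5\rho^{1/2}$ for small $\eta$, and
\[
|\xi_{j+1}|^2-|\xi_j|^2=-2p_j\,\xi_{j+1}\cdot n_j-p_j^2\le CE^5\rho^{1/2}p_j .
\]
Summing and using Lemma \ref{bounds}, we get $|\xi_k|\le CE^5\rho^{1/4}$. The gradient of $\Phi_2$ in $Q_k$ satisfies a bound of the same form.

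On the other hand, $z_k\in\gm_\eta$ by Lemma \ref{minimum}. From \eqref{jump}, \eqref{low} and Lemma \ref{lower} we obtain $2\vk_2(z_k)\le\rho E^2+\ve\le2\rho E^2$. Lemma \ref{minimum} then yields
\[
\rho\le\rho E^2\cdot CE^5\rho^{1/4}.
\]
Thus $\rho\ge cE^{-28}$, which is false if $c_0$ is small.
\end{proof}

\subsection{Convergence to a circle}

\begin{proof}[Proof of Theorem \ref{global}]
By Lemma \ref{nochord} we have $M_2\equiv0$. We use \eqref{jump} and Lemma \ref{lower}, and let $\eta\to0$. This gives $\vk\ge-\rho E^2$ on $\gm$. So the tangent angle $\vartheta$ decreases by at most $\beta=\rho E^3$ along any arc.

Suppose that $Z\ne\emptyset$. A pair $(x,x')$ divides $\gm$ into two loops. The increments of $\vartheta$ along them are odd multiples of $\pi$, are at least $-\beta$, and have sum $2\pi$. Hence both equal $\pi$. If we normalize $\vartheta(x)=0$, then $-\beta\le\vartheta\le\pi+\beta$ on the first loop. There $\sin\vartheta\ge-\beta$ everywhere, and $\sin\vartheta\ge1/2$ on an arc of length $\ell$. But the integral of $\sin\vartheta$ over a loop is zero. So $\ell/2\le\beta E$, that is, $\rho\ge cE^{-5}$. This is false for small $c_0$.

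Therefore $\gm$ is embedded and $\mu=0$. Put $\ve_0=E^{3/2}\|W\|$. By \eqref{moment}, $|2\vk-A_0\circ\gm|\le\ve_0$. We have $\int\vk\tau\,ds=0$, while by Green's formula the modulus of $\int(A_0\circ\gm)\,\tau\,ds$ is $|\nabla A_0|$ times the enclosed area. The area inside a Jordan curve is at least $4\pi^3(\int\vk^2ds)^{-2}$, by \cite{BH,FKN}. Hence $|\nabla A_0|\le CE^3\ve_0$, and the oscillation of $\vk$ is at most $CE^4\ve_0$.

Finally, \eqref{weak} with $\phi=\gm-\gm(0)$ gives $|\int(1-\vk^2)ds|\le\ve_0$. So $|\vk^2-1|\le\ve_0/L\le E\ve_0$ at some point. Since $\vk\ge-1/2$, it follows that $|\vk-1|\le CE^4\ve_0$ everywhere. Thus $E-4\pi\le CE^{12}\|W\|^2$ under assumption \eqref{small}.
\end{proof}

\begin{thm}\label{grayson}
Let $\lm=1$, and let $\gm_0$ be a closed configuration, for instance any Jordan curve which is an $H^2$ immersion. Put $E_0=\mE(\gm_0)$. The solution starting at $\gm_0$ satisfies
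\[
\mE(\gm(t))-4\pi\le(E_0-4\pi)\exp\big(-c\,E_0^{-70}\,t\big)\qquad\text{for all }t\ge0 .
\]
For $t>CE_0^{70}\log E_0$ it is, after reparametrization, a smooth embedded solution of \eqref{flow}. It converges to a unit circle, exponentially fast in every $C^k$-norm.
\end{thm}

\begin{proof}
The decay follows from \eqref{energy} and Theorem \ref{global}. Only unit circles have energy $4\pi$. By Lemma \ref{basic} there is therefore $c>0$ such that every configuration with $\mE<4\pi+c$ is $C^1$-close to a unit circle, and hence embedded. This applies for $t>CE_0^{70}\log E_0$, and Theorem \ref{wellposed} gives smoothness.

By Theorem \ref{convergence} the solution converges in a fixed chart, and the limit is a unit circle. Theorem \ref{global} and \eqref{energy} give
\[
\int_t^\infty\|V\|\,dt'\le CE_0^{35}\big(\mE(\gm(t))-4\pi\big)^{1/2},
\]
so the convergence is exponential in $L^2$. We conclude by interpolation with the uniform $C^k$-bounds obtained at the end of Appendix B.
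\end{proof}

\section{Appendix A}

We keep the notation of Lemma \ref{finite}.

\begin{lem}
The function $\vp$ is subanalytic near $q_0$.
\end{lem}

\begin{proof}
We call a set or a map \emph{definable} if it is globally subanalytic. This class contains the semialgebraic sets, and the restrictions to compact cubes of functions analytic near them. It is closed under products, Boolean operations and projections \cite{vdDM}. So anything described from definable objects by a first order formula is definable. This includes derivatives, suprema and infima.

We first describe elastic arcs by parameters in a bounded set. Consider an elastic arc of length $l$, with $l$ and $\int\vk^2ds$ bounded. The function $k(\varsigma)=l\vk(l\varsigma)$, $0\le\varsigma\le1$, is bounded in $L^2$ and solves
\[
2k''+k^3-\lm^2l^2k=0 .
\]
By interpolation, $\|k''\|_{L^2}\le C+C\|k\|_{L^6}^3\le C+C\|k\|_{H^2}^{1/2}$. So $k(0)$ and $k'(0)$ are bounded, however short the arc is. The arc is determined by its initial point, its initial angle, and the numbers $l$, $k(0)$, $k'(0)$. Solutions of the equation for $k$ are global, by conservation of energy, and depend analytically on these data, also at $l=0$. Hence the point of the arc with parameter $\varsigma$ is a definable function of $\varsigma$ and of the data, as these range over a compact cube. The energy
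\[
l^{-1}\int_0^1k^2\,d\varsigma-2\alpha\int_0^1k\,d\varsigma+\lm^2l
\]
is definable on the part of the cube where $l>0$.

We subdivide the arcs of Lemma \ref{finite} and increase $n_0$. We may then assume that each $\gm^{v_q}$ consists of exactly $n_0$ elastic arcs with data in this cube, and that each arc is contained in one sheet of one box. Consider all tuples which consist of a partition $0=y_0<\dots<y_{n_0}=1$, the data of $n_0$ arcs, and a sheet for each arc. We impose two conditions.

First, the $j$-th arc lies in the box of its sheet. If $(z(\varsigma),y(\varsigma))$ are its coordinates, then $h_i(z(\varsigma))$ increases from $y_{j-1}$ to $y_j$ with positive derivative. Through \eqref{sheets} the arc then defines a function $v$ on $[y_{j-1},y_j]$.

Second, these functions join to a $C^1$ function $v$ on $I$. It satisfies the boundary conditions of $B$, the bound $\|v-\bar u\|_{C^1}\le r/2$, and the inequalities defining $K$.

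The maps $\Psi$, $h_i$, $g_i$ and $\bar u$ are analytic, so the set $\mathcal P$ of tuples satisfying both conditions is definable. Each tuple gives some $v\in K'$, and $\mE(v)$ and $\Pi v$ are definable functions on $\mathcal P$. For $q$ near $q_0$ the minimizer $v_q$ of $G_q$ on $K'$ arises from a tuple. Therefore
\[
\vp(q)=\inf_{\mathcal P}\big(\mE(v)+\tfrac12|\Pi v-q|^2\big)
\]
near $q_0$, and the right-hand side is definable.
\end{proof}

\section{Appendix B}

Here we prove Theorem \ref{wellposed}. We abbreviate $m(x,u,u')$ to $m(u)$.

\subsection*{Existence}
Let $K$ be a chart centred at $u_0$. Let $u^0\in K$ satisfy $\|u^0-u_0\|_{C^1}\le r/4$ and $\mE(u^0)\le E_0$. We use minimizing movements. Given a time step $h>0$, let $u^{k+1}$ minimize
\[
\mE(v)+\frac1{2h}\int_Im(u^k)(v-u^k)^2dx
\]
among $v\in K$ with $\|v-u_0\|_{C^1}\le r/2$. Then $\mE(u^k)\le E_0$ and $\sum_kh^{-1}\|u^{k+1}-u^k\|_{L^2}^2\le C$. By interpolation with the $H^2$-bound,
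\[
\|u^k-u^j\|_{C^1}\le C(|k-j|h)^{1/8}.
\]
So there is $T>0$, depending only on the chart and on $E_0$, such that the constraint $\|v-u_0\|_{C^1}\le r/2$ is inactive for $kh\le2T$. The variational inequality of $u^{k+1}$ and \eqref{semiconvex} give, for $v\in K$,
\[
\int_Im(u^k)\frac{u^{k+1}-u^k}{h}(v-u^{k+1})\,dx+\mE(v)-\mE(u^{k+1})+C\|v-u^{k+1}\|_{L^2}^2\ge0 .
\]
The constant $C$ is uniform for $v$ in an $H^2$-bounded set.

Along a sequence $h\to0$, the piecewise linear interpolants converge to some $u$, strongly in $C([0,T];C^1)$ and weakly in $H^1(0,T;L^2)$. We integrate the last inequality over an arbitrary time interval and pass to the limit, using lower semicontinuity of $\mE$. At every common Lebesgue point of $u_t$ and $\mE(u)$ we obtain
\[
\int_Im(u)u_t(v-u)\,dx+\mE(v)-\mE(u)+C\|v-u\|^2_{L^2}\ge0\qquad\text{for all }v\in K.
\]
Replacing $v$ by $u+\beta(v-u)$ and letting $\beta\to0$ gives \eqref{VI}.

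\subsection*{The energy identity and global existence}
Let $u\in L^\infty(H^2)\cap H^1(L^2)$ solve \eqref{VI} on a compact time interval. Take a closed, bounded, convex subset of $H^2$ which lies in $K$ and contains the trajectory. By \eqref{garding}, the functional $\mE+C\|\cdot\|_{L^2}^2$, extended by $+\infty$ outside this set, is convex and lower semicontinuous on $L^2$. By \eqref{VI}, its subdifferential at $u(t)$ contains $-mu_t+2Cu$. The chain rule \cite[Lemme 3.3]{Brezis} shows that $\mE(u(t))$ is absolutely continuous, with derivative $-\int mu_t^2\,dx=-\|V\|^2$. This proves \eqref{energy}.

By Lemma \ref{basic}, finitely many sets $\{u\in K:\|u-u_0\|_{C^1}<r/4\}$ cover $\{\mE\le E_0\}$, up to reparametrization and translation. So $T$ can be chosen to depend only on $E_0$. Concatenating local solutions, each composed with a fixed $H^2$ diffeomorphism, we get a solution for all times.

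\subsection*{Uniqueness}
It suffices to compare two solutions $u,v$ of \eqref{VI} in one chart. Put $w=u-v$, and add the two inequalities. Using \eqref{garding} and $\|m(u)-m(v)\|_{L^2}\le C\|w\|_{H^1}$, we find
\[
\int_Im(u)\,w\,w_t\,dx+c\|w\|_{H^2}^2\le C\|w\|_{L^2}^2+C\|v_t\|_{L^2}\|w\|^2_{H^1}.
\]
Let $y(t)=\int m(u)w^2dx$, and let $m_2,m_3$ be the derivatives of $m$ with respect to its second and third arguments. Then
\[
y'=2\int_Im(u)\,w\,w_t\,dx+\int_Iu_t\big(m_2w^2-\pd_x(m_3w^2)\big)\,dx .
\]
For functions which are smooth in time this follows by integration by parts, since $w=0$ on $\pd I$. The general case follows by mollification in time, which converges in $L^2(H^2)$, in $H^1(L^2)$ and in $C(C^1)$. Since $u$ is bounded in $H^2$, the last integral is at most $C\|u_t\|_{L^2}\|w\|_{H^1}^2$. Now $\|w\|^2_{H^1}\le C\|w\|_{L^2}\|w\|_{H^2}$, and Young's inequality gives
\[
y'\le C\big(1+\|u_t\|_{L^2}^2+\|v_t\|_{L^2}^2\big)\,y .
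\]
The coefficient is integrable, so uniqueness follows from Gronwall's lemma.

A smooth embedded solution of \eqref{flow} with the given boundary conditions satisfies \eqref{VI} with equality. It therefore coincides with our solution.

\subsection*{Regularity without contact}
Suppose that the solution is embedded on an open time interval. Then $\mu=0$ in \eqref{EL}. Hence $u(t)\in H^4$ for almost every $t$, and
\[
m\,u_t+2a_2u''''=f(x,u,u',u'',u'''),\qquad |f|\le C(1+|u''|)(1+|u''|^2+|u'''|),
\]
with $f$ smooth. Interpolation with the $H^2$-bound gives $\|f\|_{L^2}\le C(1+\|u\|_{H^4}^{3/4})$, so $u\in L^2(H^4)$. Interpolating again, we get $u''\in L^{10}$ and $u'''\in L^{10/3}$ in space-time. Thus $f\in L^{5/2}$.

The leading coefficient $2a_2/m$ is H\"older continuous, so interior parabolic $L^p$ estimates apply. Together with the parabolic Sobolev embedding they give, locally, first $f\in L^p$ for all $p<5$ and then $f\in L^p$ for all $p<\infty$. Hence $u'''$ is H\"older continuous, and Schauder estimates give smoothness. The resulting bounds on an interior space-time cylinder depend only on the chart, on the energy, and on the size of a larger cylinder where the solution is embedded. In particular they are uniform in time for a closed embedded solution which stays in a fixed chart. \qed

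\end{document}
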